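\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathcal G}
\newcommand{\NN}{\mathcal N}
\newcommand{\E}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ent}{ent}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\loops}{loops}

\title{Limit shapes for Temperley--Lieb immanants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the exponential growth rate of the Temperley--Lieb immanants, the degree two
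part of the dual canonical basis of the Grassmannian, on large doubly periodic networks.
For nondegenerate boundary data the rate is the maximum of an explicit concave functional
on maps into the product of a real tree and a line. The maximizer is unique, and is the
limit shape of the double dimer model conditioned on its boundary pairing.
\end{abstract}
\maketitle

\section{Introduction}
Planar dimer networks and planar resistor networks both give points of totally nonnegative
Grassmannians. Functions on these spaces that count configurations with prescribed boundary
connections appear in the works of Rhoades--Skandera \cite{RS}, Kenyon--Wilson
\cite{KW1,KW2}, Lam \cite{Lam15,Lam19} and Gao--Lam--Xu \cite{GLX}. We ask how large such
a function is on a large network, and which configurations account for its size.

\subsection{Pl\"ucker coordinates and Temperley--Lieb immanants}
Let $\Gamma$ be a weighted bipartite graph in a disk. The Pl\"ucker coordinates
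$\Delta_I(\Gamma)$ count dimer covers, and they form the degree one part of Lusztig's dual
canonical basis. On a large piece of a periodic graph, their growth is given by the
variational principle of Cohn, Kenyon and Propp \cite{CKP}; see \cite{KOS,Kuc} for general
periodic weights. One maximizes $\int\ent(\nabla h)$ over real height functions $h$,
where $\ent$ is an explicit concave function on a polygon $\NN$.

The degree two part of the dual canonical basis consists of the Temperley--Lieb immanants
$F_{\tau,T}$ \cite{Lam15,Lam19}. They count double dimer configurations whose boundary
points are joined according to a noncrossing matching $\tau$. In \cite{GLX} they are the
model for the Bush basis of the grove algebra. Each product $\Delta_I\Delta_J$ is a sum of
immanants, so the classical theory gives upper bounds. It does not isolate a single
$\tau$. Determinant formulas are known for tripartite pairings \cite{KW2}, while the
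general formulas of \cite{KW1} are sums with signs.

\subsection{The variational principle}
A double dimer configuration has two heights. One is the average $h$ of the two dimer
heights. The other, $y$, takes values in the tree dual to $\tau$, and records the position
of a face relative to the strands. In a scaling limit we get a domain $\Omega$, a real
tree $Y$, boundary values $b:\partial\Omega\to Y\times\R$, and a map
$u=(y,h):\overline\Omega\to Y\times\R$ extending $b$.

A Lipschitz map to a tree has almost everywhere a gradient $\sigma$, defined up to sign.
We call $\nabla h\pm\sigma$ the \emph{slopes} of $u$, and define
\begin{equation}\label{eq:E}
\E(u)=\int_\Omega\big(\ent(\nabla h+\sigma)+\ent(\nabla h-\sigma)\big)\,dx
\end{equation}
on the \emph{admissible} maps of Definition~\ref{def:adm}. We say that $b$ is
\emph{nondegenerate} if some admissible map has both slopes in the interior of $\NN$
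almost everywhere.

\begin{theorem}\label{thm:main}
Let $\Gamma_N$ be regions in a doubly periodic bipartite graph as in
Section~\ref{sec:periodic}. Suppose that $(\Gamma_N,\tau_N,T_N)$ converges to
$(\Omega,Y,b)$ in the sense of Definition~\ref{def:conv}, and that $b$ is nondegenerate.
\begin{enumerate}
\item The functional $\E$ has a unique maximizer $u_*$ among admissible maps.
\item We have $\lim_{N\to\infty}N^{-2}\log F_{\tau_N,T_N}(\Gamma_N)=\E(u_*)$.
\item For each $\rho>0$ there is $\kappa>0$ such that, for large $N$, the configurations
whose rescaled height is at distance at least $\rho$ from $u_*$ contribute at most
$e^{-\kappa N^2}F_{\tau_N,T_N}(\Gamma_N)$.
\end{enumerate}
\end{theorem}

The tree $Y$ is an arbitrary compact real tree, so its branch points may be dense. Where
$y$ stays on an arc, $u_*$ consists of two ordinary dimer limit shapes
(Corollary~\ref{cor:local}). Around a branch point of odd degree these two sheets cannot
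be labeled consistently.

\begin{figure}[t]
\centering
\begin{tabular}{|c|c|}
\hline
Pl\"ucker coordinate $\Delta_I$ & Immanant $F_{\tau,T}$\\
Dimer covers & Double dimers with pairing $\tau$\\ \hline
Heights in $\R$ & Heights in $Y\times\R$\\
$\ent(\nabla h)$ & $\ent(\nabla h+\sigma)+\ent(\nabla h-\sigma)$\\
Linear interpolation & Geodesic interpolation\\ \hline
\end{tabular}
\caption{The variational principle in degrees one and two}
\end{figure}

\subsection{Groves and tree-valued heights}
The closest earlier result is Kenyon's limit shape theorem for groves \cite{Ken}. There
the limit is a single measured foliation with finitely many singularities. That theorem
concerns the grove coordinates, which have degree one. Our problem couples a tree-valued
height to a real one, and it reduces to Kenyon's functional in a symmetric case
(Corollary~\ref{cor:even}).

Menz and Tassy \cite{MT} proved a variational principle for homomorphisms from $\Z^m$ to a
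regular tree, with a surface tension that is not explicit. We follow them in gluing by a
discrete Kirszbraun theorem, here in a directed form. The target $Y\times\R$ is suggested
by the description of webs through affine buildings in \cite{FKK}. Geodesic interpolation
is a standard tool for harmonic maps into trees \cite{GS}.

\subsection{Higher degree}
We do not treat the Bush basis or canonical bases of degree at least three, and we do not
address the conjectures of \cite{GLX}. We expect buildings of higher rank to replace the
tree in those cases. For degenerate $b$ we prove only the upper bound in
Theorem~\ref{thm:main}(2).

\section{Background}
This section fixes notation and records two estimates for ordinary dimers.

\subsection{Periodic graphs}\label{sec:periodic}
Let $\G$ be a connected bipartite plane graph with bounded faces and positive edge weights
$\wt(e)$. We assume that $\Z^2$ acts by translations preserving colors and weights, with
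finite quotient. We also fix a periodic function $\omega$ on edges, with values in $(0,1)$
and sum $1$ at each vertex, whose existence is part of our assumptions. The square and
honeycomb lattices with any periodic weights are examples.

Choose a point $x_f$ in each face $f$, periodically. A step $f\to g$ of the dual graph
across an edge $e$ is \emph{positive} if the black end of $e$ is on its left. The
\emph{height function} of a perfect matching $M$ is defined, up to a constant, by
\[h(g)-h(f)=\mathbf 1_M(e)-\omega(e)\]
on positive steps. Give such a step length $\ell=1-\omega(e)$, and give its reverse length
$\ell=\omega(e)$. Let $D(f,g)$ be the least length of a dual path from $f$ to $g$. Then
$h(g)-h(f)\le D(f,g)$. Reducing a height function modulo $1$ gives a function $c$ from
faces to $\R/\Z$ such that every path from $f$ to $g$ has length congruent to $c(g)-c(f)$.

For $v\in\Z^2$ let $\|v\|=\lim_k D(f,f+kv)/k$. This extends to a convex, positively
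homogeneous function on $\R^2$, positive away from $0$, which need not be even. By
subadditivity,
\begin{equation}\label{eq:norm}
D(f,g)\ge\|x_g-x_f\|-O(1).
\end{equation}
Put $\NN=\{s\in\R^2: s\cdot v\le\|v\|\text{ for all }v\}$. Its interior contains $0$.

\subsection{Regions and immanants}
A simple closed dual path $\gamma$ bounds a \emph{region} $\Gamma$. Its interior vertices
are the vertices inside $\gamma$. Its edges are those inside $\gamma$, together with the
\emph{boundary edges} crossed by $\gamma$, each of which ends at its own boundary vertex.
Its faces are those on or inside $\gamma$, and the faces on $\gamma$ are the
\emph{boundary faces}. Let $D_\Gamma\ge D$ be the distance along dual paths in $\Gamma$. A
\emph{matching} of $\Gamma$ covers each interior vertex exactly once.

A \emph{double dimer configuration} is a function $m$ from the edges of $\Gamma$ to
$\{0,1,2\}$ with sum $2$ at each interior vertex. Edges with $m(e)=1$ are \emph{single}.
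They form loops, and \emph{strands} which join boundary vertices according to a partial
noncrossing matching $\tau$. Let $T$ consist of the black boundary vertices used twice and
the white boundary vertices not used. We say that $m$ has \emph{type} $(\tau,T)$.
Following \cite{Lam15},
\[F_{\tau,T}(\Gamma)=\sum_{m\text{ of type }(\tau,T)}2^{\loops(m)}\prod_e\wt(e)^{m(e)}.\]
The type determines $m$ on the boundary edges.

\subsection{The entropy function}
A perfect matching $M$ of the torus $\G/k\Z^2$ lifts to a matching of $\G$ with height
$s(M)\cdot x_f+O(1)$, for some slope $s(M)$. For $B\in\R^2$ set
\[Z_k(B)=\sum_M\wt(M)\,e^{k^2B\cdot s(M)}.\]
Fix dual paths from a face $f_0$ to $f_0+(1,0)$ and to $f_0+(0,1)$. Let $n_i(e)$ be the
signed number of times that the translates of the $i$th path cross $e$. Put
\[\beta(e)=B_1n_1(e)+B_2n_2(e),\qquad \wt_B=\wt\cdot e^{\beta},\qquad
\bar\beta=\sum_{e\in\G/\Z^2}\omega(e)\beta(e).\]
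Let $K_B(z,w)$ be the Fourier transform of a periodic Kasteleyn matrix for $\wt_B$.

We use the following results of Kenyon, Okounkov and Sheffield. Part (3) comes from their
theorem that the spectral curve is a Harnack curve; see also \cite{MR}.

\begin{theorem}[\cite{KOS}]\label{thm:KOS}\
\begin{enumerate}
\item The set $\NN$ is the convex hull of the slopes $s(M)$. It is a polygon, congruent to
the Newton polygon of $\det K_0(z,w)$.
\item The limit $R(B)=\lim_k k^{-2}\log Z_k(B)$ exists, and $R(B)+\bar\beta$ is the mean
of $\log|\det K_B(z,w)|$ over $|z|=|w|=1$.
\item The convex function $R$ is continuously differentiable. Its gradient takes every
value in the interior of $\NN$, and only finitely many values on $\partial\NN$.
\end{enumerate}
\end{theorem}

Define $\ent(s)=\inf_B\,(R(B)-B\cdot s)$ for $s\in\NN$. It is concave and continuous. Its
supergradients at $s$ are the vectors $-B$ with $\nabla R(B)=s$. Let $\NN'$ be the image
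of $\nabla R$. By convex duality \cite[\S23]{Roc} we have two further properties.
\begin{enumerate}
\item[(E1)] The function $\ent$ is not affine on any segment meeting the interior of $\NN$.
\item[(E2)] At a point of $\NN\setminus\NN'$, its derivative towards any interior point is
$+\infty$.
\end{enumerate}

For a large square $S$ with sides parallel to the axes, fix a region $\Gamma(S)$ inside $S$
whose boundary path surrounds the center and stays within bounded distance of
$\partial S$. Call a height function \emph{$(s,\eps)$-flat} on a square of side $n$ if
there it is within $\eps n$ of $s\cdot x_f$ plus a constant. The next two lemmas are
versions of the local estimates in \cite{CKP,Kuc}. We prove them in the form we need.

\begin{lemma}\label{lem:up}
Given $s\in\NN$ and $\eta>0$, there is $\eps>0$ such that for every square $S$ of large
side $n$, the $(s,\eps)$-flat matchings of $\Gamma(S)$ have total weight at most
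$e^{n^2(\ent(s)+\eta)}$.
\end{lemma}
\begin{proof}
Choose $B$ with $R(B)-B\cdot s<\ent(s)+\eta/2$. The translates of the two fixed paths form
about $n$ horizontal and $n$ vertical lines across $S$. Height increments telescope along
them, so a flat matching satisfies
\[\wt_B(M)=\wt(M)\exp\big(n^2(B\cdot s+\bar\beta)+O(\eps n^2+n)\big).\]
It is therefore enough to bound the $\wt_B$-weight of all matchings by
$\exp(n^2(R(B)+\bar\beta)+o(n^2))$.

There are $e^{O(n)}$ choices of boundary edges, each of weight $e^{O(n)}$. Fix one and
delete the vertices it covers. A cycle of the remaining graph encloses no deleted vertex,
so by Kasteleyn's theorem its matchings are counted by the absolute value of a minor. This
minor is obtained from the Kasteleyn matrix of a torus of side $k=n+O(1)$ by deleting
$O(n)$ rows and columns. Hence it is at most the product of all but the $O(n)$ smallest
singular values of that matrix.

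These are the singular values $\mu_i(z,w)$ of the matrices $K_B(z,w)$ with $z^k=w^k=1$.
For $0<\zeta<1$ the product is thus at most
\[\zeta^{-O(n)}\prod_{z^k=w^k=1}\ \prod_i\max(\mu_i(z,w),\zeta).\]
Its logarithm divided by $n^2$ tends to the mean of $\sum_i\log\max(\mu_i,\zeta)$. As
$\zeta\to0$, this mean decreases to $R(B)+\bar\beta$.
\end{proof}

\begin{lemma}\label{lem:low}
Let $s$ be interior to $\NN$ and let $\eta,\eps>0$. For every square $S$ of large side
$n$, there is a family of perfect matchings of $\G$, all $(s,\eps)$-flat on $S$, whose
restrictions to $\Gamma(S)$ are distinct and have total weight at least
$e^{n^2(\ent(s)-\eta)}$.
\end{lemma}
\begin{proof}
Take $B$ with $\nabla R(B)=s$, and a small $\eps'>0$. As $R$ is differentiable at $B$,
Chernoff's bound shows that slopes with $|s(M)-s|>\eps'$ make up an exponentially small
part of $Z_k(B)$. So for large $k$ the other matchings of the torus have total weight at
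least $e^{k^2(\ent(s)-\eta/3)}$.

Divide the vertices of $\G$ into $k\times k$ blocks. There are $e^{O(k)}$ possibilities
for the set of matched edges that join different blocks. So some class of these matchings,
all with the same such set, has weight at least $e^{k^2(\ent(s)-\eta/2)}$. Fix $k$ and one
member $M_0$ of the class. In each block well inside $S$ use any member of the class,
independently, and elsewhere use the lift of $M_0$.

The result is a perfect matching of $\G$ which differs from the lift of $M_0$ by cycles
inside single blocks. Its height is thus $s(M_0)\cdot x_f$ up to a constant and an error
bounded in terms of $k$. It is $(s,\eps)$-flat if $\eps'$ is small and $n$ is large. The
edges of $\Gamma(S)$ outside the chosen blocks affect the weight by a factor $e^{O(kn)}$.
\end{proof}

\section{Combinatorics of tree-valued height functions}
In this section we replace the global condition that $m$ have type $(\tau,T)$ by a
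Lipschitz condition. For a metric tree $(Y,d)$, define on $Y\times\R$
\[\delta\big((p,a),(q,a')\big)=d(p,q)+a'-a,\qquad
\dist\big((p,a),(q,a')\big)=d(p,q)+|a'-a|.\]
The function $\delta$ satisfies the triangle inequality, though it may be negative. A map
$v$ from a set of faces of $\Gamma$ to $Y\times\R$ is \emph{short} if
$\delta(v(f),v(g))\le D_\Gamma(f,g)$ for all $f,g$ in its domain.

\subsection{The height of a double dimer configuration}
Fix $(\tau,T)$ with $F_{\tau,T}(\Gamma)>0$. The chords of $\tau$ cut the disk into pieces.
Let $Y_\tau$ be the tree with one vertex for each piece and one edge of length $1/2$ for
each chord. Fix a vertex $o$. It is convenient to attach one more edge of length $1/2$ at
$o$, and we keep the name $Y_\tau$ for the result.

\begin{defin}
The \emph{height} of a configuration $m$ of type $(\tau,T)$ is $u_m=(y,h)$. Here $y(f)$ is
the piece that contains the face $f$ when the disk is cut along the strands of $m$, and
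$h(g)-h(f)=m(e)/2-\omega(e)$ on positive steps.
\end{defin}

Across an edge $e$, the point $y$ moves by at most $1/2$, and moves only if $m(e)=1$. This
gives $\delta\le\ell$ on every step, so $u_m$ is short.

Call a value $(p,a)$ at a face $f$ \emph{integral} if $p$ is a vertex and
$a+d(o,p)\equiv c(f)\pmod 1$. We choose the additive constant in $h$ so that $u_m$ is
integral at one boundary face. It is then integral at all boundary faces, where it depends
only on $(\tau,T)$. We call its restriction to these faces the \emph{boundary height}.
Distances between vertices are half-integers and add modulo $1$. Hence for integral values
\begin{equation}\label{eq:cong}
\delta(v(f),v(g))\equiv c(g)-c(f)\equiv D_\Gamma(f,g)\pmod 1.
\end{equation}

\begin{lemma}\label{lem:config}
Let $v=(y,h)$ be a short integral map on all faces of $\Gamma$ extending the boundary
height. Then $m(e)=2(h(g)-h(f)+\omega(e))$, computed on the positive step across $e$, is
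a double dimer configuration of type $(\tau,T)$.
\end{lemma}
\begin{proof}
Let $d=d(y(f),y(g))$. Shortness in the two directions gives $d\le m(e)/2\le1-d$, and
\eqref{eq:cong} gives $d+m(e)/2\in\Z$. So either $d=1/2$ and $m(e)=1$, or $d=0$ and
$m(e)\in\{0,2\}$. The sum of $m$ at an interior vertex is $2$, and $m$ has the prescribed
values on the boundary edges.

Label each single edge by the edge of $Y_\tau$ that $y$ traverses across it. Around an
interior vertex with two single edges, $y$ takes exactly two values, so the two labels
agree. Thus labels are constant along strands. Two boundary edges have the same label
exactly when $\tau$ pairs them. So the strands realize $\tau$.
\end{proof}

\subsection{Extension of height functions}
\begin{lemma}\label{lem:ext}
A short integral map on a nonempty set of faces of $\Gamma$ extends to a short integral
map on all faces.
\end{lemma}
\begin{proof}
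It is enough to add one face $f$. Let the given values be $(p_i,a_i)$ at $f_i$, and set
\[\alpha_i=a_i+D_\Gamma(f_i,f),\qquad
a=\min_{i,k}\tfrac12\big(\alpha_i+\alpha_k-d(p_i,p_k)\big),\qquad r_i=\alpha_i-a.\]
The case $i=k$ is included in the minimum, so $r_i\ge0$. The balls with centers $p_i$ and
radii $r_i$ meet pairwise. By Helly's theorem for trees they have a common point $p$. This
says that $\delta((p_i,a_i),(p,a))\le D_\Gamma(f_i,f)$ for all $i$.

Now let $i,k$ attain the minimum. Then $p$ lies on the geodesic $[p_i,p_k]$, at distances
$r_i$ and $r_k$ from its ends. For any $j$, the point $p$ lies on $[p_j,p_i]$ or on
$[p_j,p_k]$, say the first. Therefore
\begin{align*}
\delta((p,a),(p_j,a_j))&=d(p_i,p_j)-r_i+a_j-a\\
&=\delta((p_i,a_i),(p_j,a_j))-D_\Gamma(f_i,f)\le D_\Gamma(f,f_j).
\end{align*}
It remains to check integrality. We have $\alpha_i+d(o,p_i)\equiv c(f)$, and likewise for
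$k$. So $2r_i=\alpha_i-\alpha_k+d(p_i,p_k)$ is an integer, and $p$ is a vertex. Finally,
$a+d(o,p)=\alpha_i-d(p_i,p)+d(o,p)\equiv c(f)$.
\end{proof}

\section{The variational problem}
Let $\Omega$ be a bounded Jordan domain whose boundary has area zero. Let $Y$ be a compact
real tree, and let $b:\partial\Omega\to Y\times\R$ be continuous. In this section we prove
Theorem~\ref{thm:main}(1).

\subsection{Admissible maps and their slopes}
\begin{defin}\label{def:adm}
A continuous map $u=(y,h):\overline\Omega\to Y\times\R$ is \emph{admissible} if it equals
$b$ on $\partial\Omega$, and $\delta(u(x),u(x'))\le\|x'-x\|$ whenever the segment $[x,x']$
lies in $\Omega$.
\end{defin}

Admissible maps are uniformly Lipschitz along such segments. Comparing a point with its
nearest boundary point shows that they are equicontinuous on $\overline\Omega$. So they
form a compact set for the uniform distance.

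\begin{lemma}\label{lem:slope}
Let $u$ be admissible. For almost every $x$ there is a vector $\sigma$, unique up to sign,
such that
\[d(y(x'),y(x''))=|\sigma\cdot(x'-x'')|+o(|x'-x|+|x''-x|).\]
The slopes $s_\pm=\nabla h\pm\sigma$ lie in $\NN$ almost everywhere.
\end{lemma}
\begin{proof}
By Kirchheim's theorem \cite{Kir}, at almost every $x$ such an expansion holds with some
seminorm $\nu(x'-x'')$ as its main term. The four-point condition for trees passes to
$\nu$. Applied to $\pm v,\pm w$, it gives
\[\nu(v)+\nu(w)\le\max\big(\nu(v+w),\nu(v-w)\big).\]
Suppose that $\nu$ is a norm. By continuity there are unit vectors $v,w$ with
$\nu(v+w)=\nu(v-w)$, and both values must be $2$. Then the unit vectors $(v\pm w)/2$
violate the inequality. So $\nu$ has a kernel, and $\nu(v)=|\sigma\cdot v|$. Admissibility
gives $|\sigma\cdot v|+\nabla h\cdot v\le\|v\|$ for all $v$, which is the last claim.
\end{proof}

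Write $W_u=\ent(s_+)+\ent(s_-)$, so that $\E(u)=\int_\Omega W_u$. The function
$\ent(\nabla h+\sigma)+\ent(\nabla h-\sigma)$ is even and concave in $\sigma$. Hence
\begin{equation}\label{eq:shrink}
W_u\le\ent(\nabla h+\alpha\sigma)+\ent(\nabla h-\alpha\sigma)\qquad(|\alpha|\le1).
\end{equation}

Below, $C$ denotes constants that depend only on $\G$ and $\Omega$.

\begin{lemma}\label{lem:squares}
Let $u$ be admissible, let $\eta>0$, and let a number $\eps(x)>0$ be given for almost
every $x$. There are finitely many disjoint closed squares $Q_j\subset\Omega$, with
centers $x_j$ and sides $r_j$, that cover all but area $\eta$ of $\Omega$ and have the
following properties. Here $\eps_j=\eps(x_j)$, $\sigma_j=\sigma(x_j)$ and $W_j=W_u(x_j)$.
\begin{enumerate}
\item For $x,x'\in Q_j$,
\[\big|d(y(x),y(x'))-|\sigma_j\cdot(x-x')|\big|
+\big|h(x)-h(x')-\nabla h(x_j)\cdot(x-x')\big|\le\eps_jr_j.\]
\item We have $|\sum_jr_j^2W_j-\E(u)|\le C\eta$.
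\end{enumerate}
\end{lemma}
\begin{proof}
Around almost every point, all small squares satisfy (1), and the mean of $W_u$ on them is
within $\eta$ of its value at the center. Apply the Vitali covering theorem.
\end{proof}

Let $x_j^-$ and $x_j^+$ be corners of $Q_j$ that minimize and maximize $\sigma_j\cdot x$,
and put $p_j^\pm=y(x_j^\pm)$. By (1), for $x\in Q_j$,
\begin{equation}\label{eq:linear}
\big|d(p_j^\pm,y(x))-|\sigma_j\cdot(x-x_j^\pm)|\big|\le\eps_jr_j.
\end{equation}
In particular, $h\pm d(p_j^-,y)$ is within $\eps_jr_j$ of an affine function of slope
$s_\pm(x_j)$ on $Q_j$.

\begin{lemma}\label{lem:usc}
The functional $\E$ is upper semicontinuous.
\end{lemma}
\begin{proof}
Take squares for $u$ with a small constant $\eps$. Let $u'=(y',h')$ be admissible and
sufficiently close to $u$, and put $t'=d(p_j^-,y')$ on $Q_j$. Almost everywhere,
$|\nabla t'\cdot v|\le|\sigma'\cdot v|$ for all $v$, so $\nabla t'=\alpha\sigma'$ with
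$|\alpha|\le1$. The mean of $\nabla(h'\pm t')$ over $Q_j$ is determined by boundary
values, so it is $s_\pm(x_j)+O(\eps)$. By \eqref{eq:shrink}, Jensen's inequality and the
uniform continuity of $\ent$, we get $\int_{Q_j}W_{u'}\le r_j^2(W_j+\eta)$ when $\eps$ is
small. Summing gives $\E(u')\le\E(u)+C\eta$.
\end{proof}

\subsection{Concavity and uniqueness}
Let $u_0,u_1$ be admissible. For $0\le\lambda\le1$ define $u_\lambda$ as follows. Let
$h_\lambda=(1-\lambda)h_0+\lambda h_1$, and let $y_\lambda(x)$ be the point a fraction
$\lambda$ of the way from $y_0(x)$ to $y_1(x)$.

\begin{lemma}\label{lem:concave}
The map $u_\lambda$ is admissible. If $u_0$ has slopes $s_\pm$ and $u_1$ has slopes
$s'_\pm$, then almost everywhere
\begin{equation}\label{eq:concave}
W_{u_\lambda}\ge\min_\pm\Big(\ent\big((1-\lambda)s_++\lambda s'_\pm\big)
+\ent\big((1-\lambda)s_-+\lambda s'_\mp\big)\Big).
\end{equation}
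In particular, $\E(u_\lambda)\ge(1-\lambda)\E(u_0)+\lambda\E(u_1)$. If $u_1$ has interior
slopes almost everywhere, then so does $u_\lambda$ for $\lambda>0$.
\end{lemma}
\begin{proof}
In a tree, the distance between two points moving along geodesics at constant speeds is a
convex function of time. This gives admissibility, and also
$|\sigma_\lambda\cdot v|\le(1-\lambda)|\sigma_0\cdot v|+\lambda|\sigma_1\cdot v|$ for all
$v$. So
\[\sigma_\lambda=(1-\lambda)\alpha\sigma_0+\lambda\alpha'\sigma_1
\qquad\text{with }\alpha,\alpha'\in[-1,1].\]
As a function of $(\alpha,\alpha')$, the resulting value of $W$ is even and concave. Its
minimum is therefore attained at $(1,1)$ or $(1,-1)$, which is \eqref{eq:concave}. Each
slope of $u_\lambda$ is $(1-\lambda)$ times a point of $[s_-,s_+]$ plus $\lambda$ times a
point of $[s'_-,s'_+]$. This proves the last claim.
\end{proof}

\begin{prop}\label{prop:unique}
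If $b$ is nondegenerate, then $\E$ has exactly one maximizer.
\end{prop}
\begin{proof}
A maximizer exists by compactness and Lemma~\ref{lem:usc}.

We first show that a maximizer $u_0$ has both slopes in $\NN'$ almost everywhere.
Interpolate with a map $u_1$ that has interior slopes. The quotient
$(W_{u_\lambda}-W_{u_0})/\lambda$ is bounded below. By \eqref{eq:concave} and (E2), it
tends to $+\infty$ as $\lambda\to0$ wherever a slope of $u_0$ is outside $\NN'$. Its
integral is at most $0$, so by Fatou's lemma this set is null.

Now let $u_0,u_1$ be two maximizers. Then every $u_\lambda$ is a maximizer. Put
$\varrho=d(y_0,y_1)$. We claim that for almost every $x$, with a suitable choice of signs,
$\sigma_\lambda(x)$ is affine in $\lambda\in(0,1)$, with derivative $\nabla\varrho(x)$.

At almost every point where $\varrho=0$ we have $\nabla\varrho=0$, and then
$\sigma_\lambda=\sigma_0$. The open set where $\varrho>0$ is covered by countably many
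disks, on each of which all the geodesics $[y_0(x),y_1(x)]$ pass through one point $q$. On
such a disk put $a_0=-d(q,y_0)$ and $a_1=d(q,y_1)$, so that $\varrho=a_1-a_0$. Fix $x$ in
the disk and $0<\lambda<1$. Near $x$, the map $y_\lambda$ stays on the arc
$[y_0(x),y_1(x)]$, at signed distance $(1-\lambda)a_0+\lambda a_1$ from $q$. So
$\sigma_\lambda=(1-\lambda)\nabla a_0+\lambda\nabla a_1$, which proves the claim.

Thus the two slopes of $u_\lambda$ at $x$ move linearly, with velocities
$\nabla(h_1-h_0)\pm\nabla\varrho$. The function $W_{u_\lambda}(x)$ is concave in $\lambda$
and its integral is constant, so it is affine in $\lambda$ for almost every $x$. Then
$\ent$ is affine along the path of each slope. By (E1), a slope that moves must move
inside $\partial\NN$, and so lies outside $\NN'$ for all but finitely many $\lambda$. By
the first step and Fubini's theorem, this happens only on a null set of $x$.

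Therefore $h_1-h_0$ and $\varrho$ have zero gradient almost everywhere. They are locally
Lipschitz and vanish on $\partial\Omega$, so $u_0=u_1$.
\end{proof}

\begin{remark}
Suppose that $\Omega$ is convex and that $\delta(b(z),b(z'))\le\theta\|z'-z\|$ on
$\partial\Omega$ for some $\theta<1$. Then $b$ is nondegenerate. Indeed, the proof of
Lemma~\ref{lem:ext} works for real trees, with $\theta\|\cdot\|$ in place of $D_\Gamma$.
By compactness it extends $b$ to a dense subset of $\Omega$, one point at a time.
\end{remark}

\section{Asymptotics of Temperley--Lieb immanants}
We now prove parts (2) and (3) of Theorem~\ref{thm:main}.

\subsection{Scaling limits}
Let $\Gamma_N$ be regions bounded by paths $\gamma_N$. Suppose that
$F_N=F_{\tau_N,T_N}(\Gamma_N)$ is positive, and write $Y_N=Y_{\tau_N}$. Given maps $\pi_N$
from the vertices of $Y_N$ to $Y$, the \emph{rescaling} of a value $v=(p,a)$ is
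$\bar v=(\pi_N(p),a/N)$.

\begin{defin}\label{def:conv}
We say that $(\Gamma_N,\tau_N,T_N)$ \emph{converges} to $(\Omega,Y,b)$ if the maps $\pi_N$
and the additive constants in the boundary heights can be chosen so that the following
hold, with uniform error terms.
\begin{enumerate}
\item The image of $\pi_N$ is $o(1)$-dense, and $d(\pi_Np,\pi_Nq)=d(p,q)/N+o(1)$.
\item Every compact subset of $\Omega$ lies inside $\gamma_N/N$ for large $N$.
\item For each boundary face $f$ there is $z\in\partial\Omega$ such that $x_f/N=z+o(1)$
and the rescaled boundary height at $f$ is within $o(1)$ of $b(z)$.
\end{enumerate}
\end{defin}

\begin{remark}
This places no restriction on the pairings. Suppose that $\gamma_N$ has $O(N)$ steps, and
that $\gamma_N/N$, run at constant speed, converges uniformly to a homeomorphic
parametrization of $\partial\Omega$. The rescaled boundary heights are then
equicontinuous, and they visit every vertex of $Y_N$ except the added leaf. So a
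subsequence converges, by Gromov's compactness theorem.
\end{remark}

Assume convergence from now on. Let $\bar x_f$ be a point of $\overline\Omega$ nearest to
$x_f/N$. The \emph{distance} from a configuration $m$ to a map $u$ is
$\max_f\dist(\bar u_m(f),u(\bar x_f))$.

Compact subsets of the exterior of $\Omega$ are eventually outside $\gamma_N/N$, and every
point of $\partial\Omega$ is a limit of exterior points. So for fixed $\rho$ and large
$N$, a face with $\bar x_f$ within $\rho$ of $\partial\Omega$ can be joined to a boundary
face in $O(\rho N)$ steps. Since $u_m$ is short, there is a function $\vartheta(\rho)$,
tending to $0$ with $\rho$, such that
\begin{equation}\label{eq:layer}
\dist(\bar u_m(f),b(z))\le\vartheta(\rho)\qquad
\text{if }z\in\partial\Omega\text{ and }|\bar x_f-z|\le\rho.
\end{equation}
This holds for all large $N$ and all configurations $m$ of type $(\tau_N,T_N)$.

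\begin{lemma}\label{lem:compact}
Every sequence of configurations $m_N$ of types $(\tau_N,T_N)$ has a subsequence whose
distance to some admissible map tends to $0$.
\end{lemma}
\begin{proof}
By shortness and \eqref{eq:layer}, the rescaled heights are asymptotically equicontinuous.
So a subsequence converges to a continuous map $u$ extending $b$. For $v\in\Z^2$, choose a
dual path from $f$ to $f+kv$ with length close to $k\|v\|$. Repeating it gives paths that
stay within bounded distance of a line in the direction $v$. Shortness along these paths
gives $\delta(u(x),u(x'))\le\|x'-x\|$ for segments in $\Omega$ of rational direction. The
other segments follow by continuity.
\end{proof}

\subsection{The upper bound}
\begin{prop}\label{prop:upper}
Let $u$ be admissible and let $\eta>0$. There is $\rho>0$ such that, for large $N$, the
configurations within distance $\rho$ of $u$ contribute at most
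$\exp(N^2(\E(u)+C\eta))$ to $F_N$.
\end{prop}
\begin{proof}
Choose $\eps(x)$ so that Lemma~\ref{lem:up} holds for both slopes of $u$ at $x$, with
$3\eps(x)$ in place of $\eps$. Take the squares of Lemma~\ref{lem:squares}, and let
$\rho<\frac12\min_j\eps_jr_j$. Choose vertices $q_j\in Y_N$ with $\pi_N(q_j)\to p_j^-$.

We account for the factor $2^{\loops(m)}$ by giving each loop a sign. For a vertex $q$ of
$Y_N$, put
\[t_q(f)=d(q,y(f))+\tfrac12\sum_{\text{loops around }f}(\text{sign of the loop}),\]
where $u_m=(y,h)$. This function changes by $\pm1/2$ across single edges and is unchanged
across the others. Therefore $h\pm t_q$ are the height functions of two matchings
$M^q_\pm$ of $\Gamma_N$ with sum $m$. On the edges of a loop, these matchings do not
depend on $q$, and any one edge determines the sign.

There are $O(N^2)$ faces, each surrounded by $O(N)$ loops. By Hoeffding's inequality, for
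at least half of the choices of signs, the sum over loops is at most $N^{2/3}$ in absolute
value at every face. Keep only these choices. If $m$ is within $\rho$ of $u$, then
\eqref{eq:linear} shows that $M^{q_j}_\pm$ is $(s_\pm(x_j),3\eps_j)$-flat on
$\Gamma(NQ_j)$ for large $N$.

Record the pair $M^{q_j}_\pm$ on $\Gamma(NQ_j)$ for each $j$, and the pair $M^o_\pm$ on
the remaining edges. This record determines $m$ and the signs. There are at most
$C\eta N^2$ remaining edges. By Lemma~\ref{lem:up}, the total weight is at most
\[2\,e^{C\eta N^2}\prod_j\exp\big(N^2r_j^2(W_j+2\eta)\big).\]
Now apply Lemma~\ref{lem:squares}(2).
\end{proof}

\subsection{The lower bound}
We first compare an admissible map with the lengths of dual paths.

\begin{lemma}\label{lem:path}
Let $u$ be admissible and let $L,\xi>0$. For large $N$, every dual path $P$ in $\Gamma_N$
from $f$ to $g$ with $\ell(P)\le LN$ satisfies
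\[\delta(u(\bar x_f),u(\bar x_g))\le\ell(P)/N+\xi.\]
\end{lemma}
\begin{proof}
Fix a small $\rho$. Step lengths are bounded below, so the rescaled path has bounded
Euclidean length. Suppose first that it stays at distance more than $\rho/2$ from
$\partial\Omega$. Cut it into boundedly many pieces of diameter less than $\rho/2$. The
chord of each piece lies in $\Omega$, so \eqref{eq:norm} gives the inequality with error
$O(1/N)$.

Otherwise let $f'$ and $g'$ be the first and last faces of $P$ within $\rho$ of
$\partial\Omega$. The previous case applies before $f'$ and after $g'$. Between them we
use the shortness of $u_m$, for any configuration $m$ of type $(\tau_N,T_N)$. By
\eqref{eq:layer} and the continuity of $u$, the values of $\bar u_m$ at $f'$ and $g'$ are
close to those of $u$, with an error that tends to $0$ with $\rho$.
\end{proof}

\begin{prop}\label{prop:lower}
If $u$ is admissible and has interior slopes almost everywhere, then
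$\liminf_N N^{-2}\log F_N\ge\E(u)$.
\end{prop}
\begin{proof}
Fix a small $\eta>0$. For almost every $x$, both slopes lie in $(1-\theta(x))\NN$ for some
$\theta(x)>0$. Let $C_0$ be the absolute constant in \eqref{eq:close} below, and choose
\[\eps(x)=\frac{\theta(x)}{C_0+2}\,\min\{\|v\|:|v|\ge\eta/3\}.\]
Take the squares of Lemma~\ref{lem:squares}. For $x,x'\in Q_j$ with
$|x-x'|\ge\eta r_j/3$, part (1) of that lemma gives
\begin{equation}\label{eq:slack}
\delta(u(x),u(x'))\le(1-\theta(x_j))\|x'-x\|+\eps_jr_j\le\|x'-x\|-(C_0+1)\eps_jr_j.
\end{equation}
Let $Q'_j$ be the concentric square of side $(1-\eta)r_j$. We call $\Gamma(NQ'_j)$ the
$j$th \emph{tile}.

\emph{Step 1: heights on a tile.}
Choose vertices $q^\pm\in Y_N$ with $\pi_N(q^\pm)\to p_j^\pm$. Let
$\varphi:\frac12\Z\to Y_N$ be a walk along edges that follows the geodesic from
$\varphi(0)=q^-$ to $q^+$, and moves back and forth on a single edge before and after.

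Take any pair of matchings from the families of Lemma~\ref{lem:low}, for the slopes
$s_\pm(x_j)$ and with $\eps=\eps_j$. Normalize their heights $h_\pm$ so that
$h_\pm\equiv c-d(o,q^-)\pmod1$, and so that on the tile $h_\pm/N$ is within
$\eps_jr_j+o(1)$ of
\[h(x_j)+\nabla h(x_j)\cdot(\bar x_f-x_j)\pm\sigma_j\cdot(\bar x_f-x_j^-).\]
On the faces of the tile define
\[v=\Big(\varphi\Big(\frac{h_+-h_-}2\Big),\ \frac{h_++h_-}2\Big).\]
This map is integral, since $d(o,\varphi(t))\equiv d(o,q^-)+t$. It is short, since
\[\delta(v(f),v(g))\le\max_\pm\big(h_\pm(g)-h_\pm(f)\big)\le D(f,g).\]

In a tree, if $d(p^-,w)+d(w,p^+)\le d(p^-,p^+)+e$, then $w$ is within $e/2$ of
$[p^-,p^+]$. Its position is therefore determined up to $O(e)$ by $d(p^-,w)$. Apply this
to $y(\bar x_f)$, using \eqref{eq:linear}, and to the tree coordinate of $\bar v(f)$. For
an absolute constant $C_0$ and large $N$ we obtain, on the tile,
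\begin{equation}\label{eq:close}
\dist(\bar v(f),u(\bar x_f))\le C_0\eps_jr_j.
\end{equation}

\emph{Step 2: gluing.}
Make such a choice on every tile, and let $v$ be the boundary height on the boundary
faces. We claim that $v$ is short for large $N$, uniformly in the choices. Let $P$ be a
dual path between faces $f,g$ in its domain. We must show that
$\delta(v(f),v(g))\le\ell(P)$.

This is known if $f,g$ are in the same tile. It is also known if both are boundary faces,
because $F_N>0$. The left side is $O(N)$, so we may assume that $\ell(P)=O(N)$.

Suppose that $f$ is in tile $j$ and $g$ is in a different tile $k$. Cut $P$ just before it
first leaves $NQ_j$ and just after it last enters $NQ_k$. Apply \eqref{eq:norm} and
\eqref{eq:slack} to the two end pieces, and Lemma~\ref{lem:path} to the middle piece. This
gives
\[\ell(P)/N\ge\delta(u(\bar x_f),u(\bar x_g))+(C_0+1)(\eps_jr_j+\eps_kr_k)-\xi-o(1).\]
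On the other hand, \eqref{eq:close} gives
\[\delta(v(f),v(g))/N\le\delta(u(\bar x_f),u(\bar x_g))+C_0(\eps_jr_j+\eps_kr_k)+o(1).\]
The claim follows on taking $\xi<\min_j\eps_jr_j$. If one of $f,g$ is a boundary face, we
omit the corresponding end piece and its terms, since $\bar v$ is within $o(1)$ of $u$
there.

\emph{Step 3: counting.}
By Lemmas~\ref{lem:ext} and~\ref{lem:config}, each choice gives a configuration $m$ of
type $(\tau_N,T_N)$. On each tile, $m$ is the sum of the two chosen matchings.

Given $m$, each loop or path of single edges in a tile can be split between the two
matchings in two ways. There are $O(N)$ such paths, because they end on the boundaries of
the tiles. So at most $2^{\loops(m)+O(N)}$ choices give the same $m$. At most $C\eta N^2$
edges lie outside the tiles. By Lemma~\ref{lem:low},
\[F_N\ge e^{-C\eta N^2-O(N)}\prod_j\exp\big(N^2(1-\eta)^2r_j^2(W_j-2\eta)\big).\]
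Apply Lemma~\ref{lem:squares}(2) and let $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (1) is Proposition~\ref{prop:unique}. Interpolate $u_*$ with a map that has interior
slopes. Lemma~\ref{lem:concave} and Proposition~\ref{prop:lower} then give
$\liminf N^{-2}\log F_N\ge\E(u_*)$.

For the upper bound, cover the compact set of admissible maps by finitely many balls, each
of half the radius supplied by Proposition~\ref{prop:upper}. By Lemma~\ref{lem:compact},
for large $N$ every configuration lies in one of the balls of full radius. So
$\limsup N^{-2}\log F_N\le\max\E$. This argument does not use nondegeneracy, and it
completes part (2).

For part (3), apply the same covering argument to the compact set of admissible maps at
distance at least $\rho$ from $u_*$. By Lemma~\ref{lem:usc} and uniqueness, the maximum of
$\E$ on this set, if it is nonempty, is less than $\E(u_*)$.
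\end{proof}

\section{Connections to dimer and grove limit shapes}
We keep the assumption that $b$ is nondegenerate, and write $u_*=(y_*,h_*)$.

\begin{cor}\label{cor:local}
Suppose that $y_*$ maps a closed disk $U\subset\Omega$ into an arc of $Y$, and let $t$ be
its arclength coordinate. Then each of $h_*+t$ and $h_*-t$ maximizes
$\int_U\ent(\nabla g)$ among Lipschitz functions $g$ with gradient in $\NN$ and the same
values on $\partial U$.
\end{cor}
\begin{proof}
Let $g_\pm$ be competitors for $h_*\pm t$. On $U$, replace $h_*$ by $(g_++g_-)/2$, and
replace $t$ by $(g_+-g_-)/2$, truncated to the range of the arc. The new map is
admissible. By \eqref{eq:shrink}, its entropy on $U$ is at least
$\int_U(\ent(\nabla g_+)+\ent(\nabla g_-))$. So neither competitor can improve on
$h_*\pm t$.
\end{proof}

If $Y$ is a finite tree, the corollary applies near every point that is not mapped to a
branch point. There the two sheets are ordinary dimer limit shapes, of the kind studied in
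\cite{KO}.

\begin{cor}\label{cor:even}
Suppose that $\NN=-\NN$, that $\ent$ is even, and that the real coordinate of $b$ is zero.
Then $h_*=0$, and $y_*$ is the unique maximizer of $\int_\Omega\ent(\sigma)$ over maps $y$
with $(y,0)$ admissible. Along any sequence converging to $(\Omega,Y,b)$,
\[\lim_{N\to\infty}N^{-2}\log F_{\tau_N,T_N}(\Gamma_N)=2\max_y\int_\Omega\ent(\sigma).\]
\end{cor}
\begin{proof}
The involution $(y,h)\mapsto(y,-h)$ preserves admissibility and $\E$, so it fixes $u_*$.
\end{proof}

The symmetry holds, for a suitable $\omega$, on the Temperley graph of a periodic
electrical network. In that case $R$ is the Ronkin function of the Laplacian, and
$\int\ent(\sigma)$ is the functional that governs groves in \cite{Ken}. So for these
boundary data, the variational problem for a Temperley--Lieb immanant is exactly twice the
one for a grove coordinate with the same tree.

\begin{thebibliography}{99}
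\bibitem{CKP} H.~Cohn, R.~Kenyon and J.~Propp, \emph{A variational principle for domino
tilings}, J. Amer. Math. Soc. 14 (2001).
\bibitem{FKK} B.~Fontaine, J.~Kamnitzer and G.~Kuperberg, \emph{Buildings, spiders, and
geometric Satake}, Compos. Math. 149 (2013).
\bibitem{GLX} Y.~Gao, T.~Lam and Z.~Xu, \emph{Electrical networks and the Grove algebra},
arXiv preprint (2022).
\bibitem{GS} M.~Gromov and R.~Schoen, \emph{Harmonic maps into singular spaces and
$p$-adic superrigidity for lattices in groups of rank one}, Publ. Math. IH\'ES 76 (1992).
\bibitem{Ken} R.~Kenyon, \emph{Determinantal spanning forests on planar graphs},
Ann. Probab. 47 (2019); arXiv:1702.03802.
\bibitem{KO} R.~Kenyon and A.~Okounkov, \emph{Limit shapes and the complex Burgers
equation}, Acta Math. 199 (2007).
\bibitem{KOS} R.~Kenyon, A.~Okounkov and S.~Sheffield, \emph{Dimers and amoebae},
Ann. of Math. 163 (2006).
\bibitem{KW1} R.~Kenyon and D.~Wilson, \emph{Boundary partitions in trees and dimers},
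Trans. Amer. Math. Soc. 363 (2011).
\bibitem{KW2} R.~Kenyon and D.~Wilson, \emph{Combinatorics of tripartite boundary
connections for trees and dimers}, Electron. J. Combin. 16 (2009).
\bibitem{Kir} B.~Kirchheim, \emph{Rectifiable metric spaces: local structure and
regularity of the Hausdorff measure}, Proc. Amer. Math. Soc. 121 (1994).
\bibitem{Kuc} N.~Kuchumov, \emph{Limit shapes for the dimer model}, arXiv:1712.08396.
\bibitem{Lam15} T.~Lam, \emph{Dimers, webs, and positroids}, J. Lond. Math. Soc. 92 (2015).
\bibitem{Lam19} T.~Lam, \emph{Cyclic Demazure modules and positroid varieties},
Electron. J. Combin. 26 (2019).
\bibitem{MT} G.~Menz and M.~Tassy, \emph{A variational principle for a non-integrable
model}, arXiv:1610.08103.
\bibitem{MR} G.~Mikhalkin and H.~Rullg{\aa}rd, \emph{Amoebas of maximal area},
Int. Math. Res. Not. (2001).
\bibitem{RS} B.~Rhoades and M.~Skandera, \emph{Temperley--Lieb immanants},
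Ann. Comb. 9 (2005).
\bibitem{Roc} R.~T.~Rockafellar, \emph{Convex Analysis}, Princeton University Press, 1970.
\end{thebibliography}

\end{document}
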